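\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\vphi}{\varphi}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\adm}{\mathrm{adm}}
\renewcommand{\Re}{\mathrm{Re}}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\bs}{\backslash}
\newcommand{\ol}{\overline}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[The Rallis inner product formula on the $L^2$-spectrum]{The Rallis inner product formula on the automorphic $L^2$-spectrum of unitary groups}
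\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(U(W),U(V))$ be any unitary dual pair over a number field with $\dim W\leq \dim V$. We extend the global theta lift from cusp forms to the residual and continuous spectrum of $U(W)$, away from an explicit singular part, and prove a Plancherel formula whose density is a value of the standard $L$-function. This gives an inner product formula and a non-vanishing criterion for theta lifts of discrete automorphic representations. Under a condition at one place, we also show that a non-zero lift preserves the multiplicity in the discrete spectrum.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $E/F$ be a quadratic extension of number fields with quadratic character $\eta$, and let $\BA$ be the adele ring of $F$. Let $G=U(W)$ and $H=U(V)$, where $W$ is a skew-hermitian space of dimension $n$ and $V$ is a hermitian space of dimension $m=n+l$ with $l\geq 0$. The Witt indices and the signatures are arbitrary. Fix a non-trivial character $\psi$ of $\BA/F$ and Hecke characters $\chi,\chi'$ of $E$ whose restrictions to $\BA^\times$ are $\eta^m,\eta^n$. These determine a Weil representation $\omega$ of $G(\BA)\times H(\BA)$ and theta kernels $\theta_\vphi(g,h)$ for $\vphi\in\omega$. The theta lift of a rapidly decreasing function $f$ on $[G]=G(F)\bs G(\BA)$ is
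$$\theta_\vphi(f)(h)=\int_{[G]}\theta_\vphi(g,h)\ol{f(g)}\,dg .$$

If $f$ lies in a cuspidal representation $\pi$, the Rallis inner product formula expresses the norm of $\theta_\vphi(f)$ through $L(\frac{l+1}{2},\pi\times\chi^{-1})$. Thus on cusp forms the theta lift is an isometry up to an $L$-value. It is natural to ask whether this describes the theta kernel on the rest of $L^2([G])$. There are three obstacles. The theta integral of a residual form or of an Eisenstein series diverges in general. The lift of a test function need not be square-integrable. Finally, the doubling integral of non-cuspidal functions does not unfold to an Euler product.

We answer the question on the {\sl regular spectrum} $L^2_\reg\subset L^2([G])$, defined in Section \ref{S:reg}. A discrete representation with cuspidal support
$$\tau_1|\cdot|^{\lambda_1}\otimes\cdots\otimes\tau_t|\cdot|^{\lambda_t}\otimes\pi_0$$
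is regular if no $\tau_i|\cdot|^{\lambda_i}$ is one of the characters $\chi|\cdot|^{\pm(l\pm1)/2}$, and the cuspidal representation $\pi_0$ does not lift to the member of the Witt tower of $V$ which is $l$ dimensions smaller ($2$ dimensions if $l=0$). In terms of Arthur parameters, a representation is excluded only if its parameter contains $\chi\boxtimes S_b$ with $b\geq l$. Already for cusp forms such a condition is needed for the lift to be square-integrable.

Give $[H]$ volume $1$, and put $c_l=1$ for $l>0$ and $c_0=\frac12$. For $\vphi,\vphi'\in\omega$, let $Z(s;\cdot,\cdot)$ be the doubling zeta integral formed with the Siegel--Weil section of $\vphi\otimes\ol{\vphi'}$; see Section \ref{S:doubling}.\\

{\bf Plancherel formula} (see Theorem \ref{T:plancherel}):
The theta integral gives rise to densely defined maps $\Theta_\vphi$ from $L^2_\reg=\int^\oplus\pi\,d\mu(\pi)$ to $L^2([H])$, and
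$$\pair{\Theta_\vphi(f),\Theta_{\vphi'}(f')}=c_l\int Z(\tfrac l2;f_\pi,f'_\pi)\,d\mu(\pi).$$

\medskip
{\bf Inner product formula} (see Theorem \ref{T:discrete}):
Let $\pi\subset L^2_\reg$ be irreducible, cuspidal or not. Then $\Theta_\vphi$ is defined on $\pi$, and
$$\pair{\Theta_\vphi(f),\Theta_{\vphi'}(f')}=c_l\Big(L(s+\tfrac12,\pi\times\chi^{-1})\,Z^*(s;f,f')\Big)\Big|_{s=l/2},$$
where $Z^*$ is the product of the normalized local zeta integrals. The lift $\Theta(\pi)$ is zero, or is an irreducible discrete representation isomorphic to $\otimes_v\theta(\pi_v)$. If the $L$-function is holomorphic at $\frac{l+1}2$, then $\Theta(\pi)\neq0$ if and only if its value there and all the normalized local integrals are non-zero.\\

{\bf Equality of multiplicities} (see Theorem \ref{T:mult}):
Let $\pi\subset L^2([G])$ be irreducible. Suppose that at one split unramified place $v$, the Satake parameter of $\pi_v\otimes\chi_v^{-1}$ avoids the numbers $q_v^{\pm(l\pm1)/2}$. Then $\pi$ is regular. If $\Theta(\pi)\neq0$, then every copy of $\Theta(\pi)$ in $L^2([H])$ is the lift of a copy of $\pi$, and the two discrete multiplicities are equal.\\

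For cusp forms, the inner product formula goes back to Rallis, and to Li \cite{Li1} in the convergent range. Outside this range it rests on the regularized Siegel--Weil formula of Kudla--Rallis \cite{KR}, Ichino \cite{I1} and Yamana \cite{Y1}, and on the second term identity. The latter was proved in weak form by Gan--Takeda \cite{GT1} and, for unitary groups, by Xiong \cite{X}. Gan--Qiu--Takeda \cite{GQT} proved it in general and deduced the inner product formula for a cuspidal representation at its first occurrence; see also \cite{Y2}. We use their identities as an input. Sakellaridis \cite{S} related the local factors of the formula to the Plancherel decomposition of the local Weil representation, and Goffeng--Mesland--\c{S}eng\"un \cite{GMS} interpreted the cuspidal formula as an isometry. Lifts of non-cuspidal forms were used by M{\oe}glin \cite{Mo} for unipotent representations. In the stable range, Li \cite{Li2} proved inequalities between multiplicities, which were sharpened to equalities in many cases in \cite{GI,CZ}. Our results do not require the stable range, and they use neither the trace formula nor the endoscopic classification.

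The proof has two main steps. First, we show that the regularized theta integral computes the true inner product whenever the lifts are square-integrable. For this we introduce a second complex variable and show that the unwanted polar line disappears in a region of absolute convergence. Second, we continue the doubling integral as a {\sl bounded operator} on $L^2([G])$, by applying the Phragm\'en--Lindel\"of principle to the operator norm, as in Stein interpolation. The idea of removing boundary terms with a commuting operator is due to Kudla--Rallis. We use it both with Hecke operators, as Ichino does, and with Langlands' spectral multipliers.

We make no claim on the complement of $L^2_\reg$. At archimedean places the local condition for non-vanishing is left in terms of zeta integrals.

Section \ref{S:notation} fixes notation. The two steps above occupy Sections \ref{S:SW} and \ref{S:operator}. They are combined in Section \ref{S:inner}, and multiplicities are compared in Section \ref{S:mult}. The appendix contains two computations with pseudo-Eisenstein series.

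\section{Notation and preliminaries}\label{S:notation}
\subsection{Spaces and groups}
We write $|\cdot|$ for the absolute value of $\BA_E^\times$. We embed $\BR_+$ diagonally at the archimedean places and parametrize it so that $|a|=a$. The characters $\chi,\chi'$ are trivial on $\BR_+$. If $Y$ is a totally isotropic subspace of dimension $k$ in a space of dimension $n'$, then $Q_Y=M_YN_Y$ denotes its stabilizer. Its modulus character is $\delta_Y=|\det_Y|^{n'-k}$. Right translation is denoted by $R$, and inner products are linear in the first variable.

Vectors in $\omega$ and sections of induced representations are taken to be finite under a maximal compact subgroup. We use local Howe duality \cite{H2,Mi,GT2}: the big theta lift of an irreducible representation $\pi_v$ has finite length, and if it is non-zero it has a unique irreducible quotient $\theta(\pi_v)$.

Let $r$ be the Witt index of $V$. For $k\leq r$, let $V_{-k}$ be obtained from $V$ by removing $k$ hyperbolic planes. Put
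$$e=\max(l,1),\qquad d=2e-l,\qquad V_c=V_{-e},$$
so that $\dim V_c=n-d$ and $d-1=|l-1|$. We say that a rapidly decreasing function {\sl has no lift to} $V_c$ if all its theta lifts to $U(V_c)$, formed with $\chi$, vanish. This condition is empty if $r<e$.

\subsection{Hecke polynomials}\label{S:Hecke}
Call a finite place $v$ {\sl good} if it splits in $E$ and $\psi,\chi,\chi'$ are unramified at $v$. Let $q$ be its residue cardinality. A unitary group $U$ is a general linear group at $v$; let $K_v$ be a maximal compact subgroup and $\CH(U_v)$ the spherical Hecke algebra. For $\nu\in\{1,\chi,\chi'\}$, let $\sP^\nu(X)\in\CH(U_v)[X]$ be the polynomial which acts on an unramified representation $\pi_v$ by $\prod_j(X-\alpha_j)$, where $(\alpha_j)$ is the Satake parameter of $\pi_v\otimes\nu^{-1}$.

Let $u$ be a function on $N_Y(\BA)\bs U(\BA)$. We say that $u$ has {\sl exponents} $x_1,\dots,x_k$ along $Y$ if the functions $a\mapsto\delta_Y^{-1/2}(a)u(ax)$ on $GL(Y)(\BA)$, after averaging $u$ over $K_v$, have the Hecke eigenvalues at $v$ of $\nu|\cdot|^{x_1}\times\cdots\times\nu|\cdot|^{x_k}$. Since the Satake transform factors through $M_Y$, we then have
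\begin{equation}\label{E:divide}
\prod_{j=1}^k(X-q^{x_j})(X-q^{-x_j})\quad\text{divides}\quad \sP^\nu(X)u .
\end{equation}
For example, if $u$ transforms on the left by $\nu(\det)|\det|^t\delta_Y^{1/2}$, then its exponents are $t-\frac{k-1}2,\dots,t+\frac{k-1}2$.

We recall the unramified correspondence at a good place \cite{H1,Mi}.
\begin{itemize}
\item[(U1)] The vectors of $\omega_v$ which are spherical for both groups form the space $\CH(G_v)\vphi_v^0=\CH(H_v)\vphi_v^0$, where $\vphi^0_v$ is the standard spherical vector.
\item[(U2)] If $\pi_v$ is unramified, the Satake parameter of $\theta(\pi_v)\otimes\chi'^{-1}$ consists of that of $\pi_v\otimes\chi^{-1}$, up to inversion, and of $q^{(l-1)/2},\dots,q^{(1-l)/2}$.
\item[(U3)] The elements $\sP^\chi(q^{\pm(d-1)/2})$ of $\CH(G_v)$ annihilate the Weil representation of any pair $(W,V')$ with $\dim V'=\dim W-d$.
\end{itemize}

\subsection{Theta functions near the cusps}
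Fix a full isotropic flag $X_1\subset\cdots\subset X_r$ in $V$. Let $A^+$ be the set of diagonal elements $a=(a_1,\dots,a_r)\in\BR_+^r$ with $a_1\geq\cdots\geq a_r\geq a_{r+1}:=1$. Below, $c$ runs over a compact subset of $H(\BA)$. If this subset is large, then the points $ac$ cover $[H]$, and
\begin{equation}\label{E:measure}
\int_{[H]}|u(h)|\,dh\ll\int_{A^+}\sup_c|u(ac)|\prod_i a_i^{2i-1-m}\,d^\times a .
\end{equation}
A monomial $\prod a_i^{y_i}$ is integrable on $A^+$ if all the partial sums $y_1+\cdots+y_t$ are negative.

In the mixed model attached to $X_r$, the kernel $\theta_\vphi$ is a sum over $(w_1,\dots,w_r)\in W^r$. Let $\theta^{(k)}_\vphi$ be the part with $w_1=\cdots=w_k=0$. The following lemma does not require $m\geq n$.

\begin{lem}\label{L:cusp}
As a function of $h$, $\theta_\vphi^{(k)}(g,h)$ is left invariant under $N_{X_k}(\BA)$ and transforms under $GL(X_k)(\BA)$ by $\chi'(\det)|\det|^{n/2}$. Its right translates restrict to theta kernels for $(W,V_{-k})$. For every $N$ there is $C$ such that
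$$(\theta_\vphi^{(j-1)}-\theta_\vphi^{(j)})(g,ac)\ll\|g\|^{C}(a_1\cdots a_{j-1})^{n/2}a_j^{-N}\qquad(1\leq j\leq r).$$
Moreover $\theta_\vphi(g,ac)\ll\|g\|^C(a_1\cdots a_r)^{n/2}$.
\end{lem}
\begin{proof}
The first two assertions are the formulas of the mixed model at the origin. The element $a$ multiplies $w_i$ by $a_i$ and contributes the factor $(a_1\cdots a_r)^{n/2}$. The Schwartz seminorms of $\omega(g,c)\vphi$ grow polynomially in $\|g\|$, and every term of $\theta^{(j-1)}_\vphi-\theta^{(j)}_\vphi$ has $w_j\neq0$. This gives the estimates.
\end{proof}

\begin{prop}\label{P:L2}
The lifts $\theta_\vphi(f)$ of a rapidly decreasing function $f$ are all square-integrable if and only if $f$ has no lift to $V_c$.
\end{prop}
\begin{proof}
Suppose that $r\geq e$ and that $f$ has no lift to $V_c$. Then $\theta_\vphi^{(e)}(f)=0$, so $\CF=|\theta_\vphi(f)|^2$ satisfies
\begin{equation}\label{E:bound}
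\CF(ac)\ll\sum_{j=1}^{e}(a_1\cdots a_{j-1})^na_j^{-N}\qquad\text{for every $N$}.
\end{equation}
In \eqref{E:measure}, the $j$-th term has partial sums $t(t-l)<0$ for $t<j$, and very negative partial sums for $t\geq j$. Hence any function satisfying \eqref{E:bound} is integrable. If $r<e$, the bound $(a_1\cdots a_r)^n$ suffices in the same way.

Conversely, suppose that $\theta^{(e)}_\vphi(f)\neq0$. Along $a=(t,\dots,t,1,\dots,1)$, with $e$ entries $t$, we have $\theta_\vphi(f)(ac)=t^{en/2}\theta^{(e)}_\vphi(f)(c)+O(t^{-N})$. The square of the norm then dominates $\int^\infty t^{e(e-l)}d^\times t=\infty$.
\end{proof}

\subsection{Doubling}\label{S:doubling}
Let $G^\Box=U(W\oplus(-W))$, with the embedding $\iota:G\times G\to G^\Box$. At archimedean places we choose maximal compact subgroups compatible with $\iota$. Let $I(s,\chi)$ be the representation induced from the character $\chi|\det|^s$ of the stabilizer of the diagonal. For a standard section $\Phi_s$, let $E(x,s,\Phi)$ be the Siegel Eisenstein series. For a function $u$ of moderate growth on $[G^\Box]$ and rapidly decreasing $f,f'$, put
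$$(u;f,f')=\int_{[G\times G]}u(\iota(g,g'))\chi(\det g')^{-1}\ol{f(g)}f'(g')\,dg\,dg',$$
and put $\CE(s;f,f')=(E(\cdot,s,\Phi);f,f')$.

For $\Re(s)\gg0$ the Eisenstein series is a sum over the rational maximal isotropic subspaces $L$. Grouping them according to $Y=L\cap W$ gives \cite{PSR}
\begin{equation}\label{E:orbits}
\chi(\det g')^{-1}E(\iota(g,g'),s,\Phi)=\sum_{\gamma\in G(F)}\Phi_s(\iota(g'^{-1}\gamma g,1))+\sum_{Y\neq0}\Xi_Y(g,g').
\end{equation}
If $p\in Q_Y(\BA)$ acts trivially on $Y^\perp/Y$, then $\iota(p,1)$ stabilizes each $L$ with $L\cap W=Y$. Therefore
\begin{equation}\label{E:Xi}
\Xi_Y(pg,g')=\chi(\det\nolimits_Yp)|\det\nolimits_Yp|^{s+n/2}\,\Xi_Y(g,g').
\end{equation}
In particular, $s+\frac12$ is an exponent of $\Xi_Y$.

Call $f$ {\sl clean at} $s$ if it is orthogonal to $\sum_Y\Xi_Y(\cdot,g')$ for all $g'$ and all sections. In that case $\CE(s;f,f')$ is equal to
$$Z(s;f,f'):=\int_{G(\BA)}\Phi_s(\iota(x,1))\pair{f',R(x)f}\,dx=\pair{\CZ(s)f',f}.$$
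Here $\CZ(s)=\int\Phi_s(\iota(x,1))R(x)^{-1}dx$. For $\Re(s)\gg0$ the function $\Phi_s(\iota(x,1))$ is integrable on $G(\BA)$, so $\CZ(s)$ is bounded, uniformly on vertical lines. The same formula defines $Z(s;\cdot,\cdot)$ on every unitary representation of $G(\BA)$.

Let $\omega^\Box$ be the Weil representation of $G^\Box\times H$ on functions on $V^n(\BA)$. For $\Phi\in\omega^\Box$, let $\Phi_s$ be the standard section with $\Phi_{l/2}(x)=\omega^\Box(x)\Phi(0)$. We use the usual identification $\omega^\Box=\omega\otimes\ol\omega$, for which
$$\theta_{\vphi\otimes\ol{\vphi'}}(\iota(g,g'),h)=\chi(\det g')\,\theta_\vphi(g,h)\,\ol{\theta_{\vphi'}(g',h)}.$$
When $\vphi,\vphi'$ are given, $\CE$, $Z$ and $\CZ$ refer to $\Phi=\vphi\otimes\ol{\vphi'}$.

\subsection{The regular spectrum}\label{S:reg}
Let $P=MN_P$ be a standard parabolic subgroup of $G$, with $M=\prod_{i=1}^tGL_{n_i}\times U(W_0)$. Let $\tau=\tau_1\otimes\cdots\otimes\tau_t\otimes\pi_0$ be an irreducible cuspidal representation of $M(\BA)$ which is trivial on $\BR_+^t$. Put
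$$I=\{i: n_i=1,\ \tau_i=\chi\}.$$
Let $\xi$ be a finite sum of products of a $\tau$-isotypic cusp form on $N_P(\BA)M(F)\bs G(\BA)$ and a smooth compactly supported function of the $\BR^t_+$-component. Its pseudo-Eisenstein series and its Mellin transform are
$$f_\xi(g)=\sum_{\gamma\in P(F)\bs G(F)}\xi(\gamma g),\qquad
\hat\xi(\lambda,g)=\int_{\BR_+^t}\xi(ag)\delta_P(a)^{-\frac12}\prod_i|\det a_i|^{-\lambda_i}d^\times a .$$
The functions $f_\xi$ are rapidly decreasing, and they span a dense subspace $\CP$ of $L^2([G])$. The latter is the orthogonal sum of the closed subspaces attached to the classes of data $(M,\tau)$ \cite[II.1, II.2]{MW}.

Call $(M,\tau)$ {\sl admissible} if the $\pi_0$-isotypic cusp forms have no lift to the space of dimension $\dim W_0-d$ in the Witt tower of $V$. This holds trivially if there is no such space. Let $\CP_\adm$ be the span of the $f_\xi$ with admissible data, and $L^2_\adm$ its closure.

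Put $j(z)=(1-\exp(-z))/z$ and $w(z)=j(n+z)j(n-z)$. The function $w$ is even, entire of exponential type, $O(|z|^{-2})$ in vertical strips, and non-zero for $|\Re(z)|<n$. For $x\in\BC$ put
$$p_x(\lambda)=\prod_{i\in I}(\lambda_i^2-x^2)\,w(\lambda_i).$$
These functions are Weyl invariant and bounded on vertical tubes, and multiplication by them preserves the space of Mellin transforms. By a theorem of Langlands \cite[III.2.1]{MW}, the rule $\hat\xi\mapsto p_x\hat\xi$ defines a bounded operator $\Delta_x$ on $L^2([G])$ which commutes with $G(\BA)$. The $\Delta_x$ commute with each other, depend polynomially on $x^2$, and satisfy $\Delta_x^*=\Delta_{\bar x}$. Define
$$\Delta=\Delta_{(l+1)/2}\,\Delta_{(l-1)/2},\qquad L^2_\reg=\text{the closure of }\Delta L^2_\adm .$$
Thus $L^2_\reg$ is the orthogonal complement of $\ker\Delta$ in $L^2_\adm$. It contains the whole subspace attached to any admissible datum with $I=\emptyset$.

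The space of square-integrable automorphic forms decomposes according to cuspidal support \cite[III.3]{MW}. If $u$ has support $(\tau,\lambda)$, then $\pair{f_\xi,u}$ depends only on finitely many derivatives of $\hat\xi$ on the Weyl orbit of $-\bar\lambda$. As $\Delta$ is self-adjoint, it acts on $u$ by $p_{(l+1)/2}(\lambda)p_{(l-1)/2}(\lambda)$. Unitarity at a good place gives $|\Re(\lambda_i)|\leq\frac{n-1}2$. Hence $u\in L^2_\reg$ if and only if the datum is admissible and $\lambda_i\neq\pm\frac{l\pm1}2$ for all $i\in I$. This is the condition of the Introduction.

\begin{prop}\label{P:vanish}
(i) If $(M,\tau)$ is admissible and $\hat\xi$ vanishes on the hyperplanes $\lambda_i=\frac{d-1}2$ for $i\in I$, then $f_\xi$ has no lift to $V_c$.

(ii) If $\Re(s)\gg0$ and $\hat\xi$ vanishes on the hyperplanes $\lambda_i=\pm(\bar s+\frac12)$ for $i\in I$, then $f_\xi$ is clean at $s$.
\end{prop}
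The proof is given in Section \ref{S:appendix}.

\section{The regularized Siegel--Weil formula}\label{S:SW}
\subsection{The known identities}
Suppose $r>0$, and put $\rho=(m-r)/2$. Let $E_H(h,s)$ be the spherical Eisenstein series on $H$ attached to the character $|\det|^{s+\rho}$ of $Q_{X_r}$. It has a simple pole at $s=\rho$ with constant residue $\kappa$. At almost all good places its Satake parameter consists of the numbers $q^y$, where $y$ runs over
\begin{equation}\label{E:satake}
\pm(s+\tfrac{r+1}2-j)\quad(1\leq j\leq r),\qquad \tfrac{m+1}2-j\quad(r<j\leq m-r).
\end{equation}
For $r\leq n$, let $B(s,\Phi)=\sum_iB_i(\Phi)(s-\rho)^i$ be the regularized theta integral of Kudla--Rallis. It has the following property. Let $z\in\CH(H_v)$, with $\Phi$ spherical at $v$, be such that $\theta_{z\Phi}$ is rapidly decreasing on $[H]$. If the transpose of $z$ acts on $E_H(\cdot,s)$ by $p(s)$, then
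\begin{equation}\label{E:B}
p(s)B(s,\Phi)=\kappa^{-1}\int_{[H]}\theta_{z\Phi}(\cdot,h)E_H(h,s)\,dh .
\end{equation}
Write $E(\cdot,s,\Phi)=\sum_{i\geq-1}A_i(\Phi)(s-\frac{m-n}2)^i$. In the next statement only, $m<n$ is allowed.

\begin{thm}[\cite{W,I1,I2,Y1,GQT}]\label{T:SW}
(i) If $m>n+r$, then $A_{-1}=0$ and $A_0(\Phi)=\int_{[H]}\theta_\Phi\,dh$.

(ii) If $m\leq n$, then $E(\cdot,s,\Phi)$ is holomorphic at $\frac{m-n}2$ and $A_0(\Phi)=2B_{-1}(\Phi)$. If $r=0$, then $B_{-1}(\Phi)$ stands for $\int_{[H]}\theta_\Phi\,dh$.

(iii) If $n<m\leq n+r$, then $A_{-1}=B_{-2}$, and
$$A_0(\Phi)=B_{-1}(\Phi)+B_0^{V_c}(\Phi')+A_{-1}(\Phi'')$$
for some $\Phi'$ and $\Phi''$. Here $B_0^{V_c}$ is a Laurent coefficient of the regularized theta integral for $V_c$, and it is omitted if $V_c$ is anisotropic.
\end{thm}
Part (iii) is \cite[Theorem 1.1]{GQT}.

\subsection{Removing the regularization}
Let $f,f'$ be rapidly decreasing, and assume that one of them has no lift to $V_c$. For $\Phi\in\omega^\Box$ put
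$$\CF(h)=(\theta_\Phi(\cdot,h);f,f').$$
The doubled theta kernels for $V_c$ pair to zero with $f,f'$. So Lemma \ref{L:cusp}, applied to $W\oplus(-W)$, shows that $\CF$ satisfies \eqref{E:bound}. Thus $\CF$ is integrable, but for $l\geq2$ it need not decrease.

\begin{prop}\label{P:residue}
Suppose $r\geq e$. Then $(B(s,\Phi);f,f')$ has at most a simple pole at $s=\rho$, and its residue is $\int_{[H]}\CF(h)\,dh$.
\end{prop}
\begin{proof}
Choose a Schwartz function $\Psi\geq0$ on $V(\BA)$ with $\Psi(0)=1$, and put
$$\vartheta(h)=\sum_{x\in V}\Psi(h^{-1}x),\qquad
\vartheta_1(h)=\sum_{x\in X_1^\perp/X_1}\int_{X_1(\BA)}\Psi(h^{-1}(x+y))\,dy .$$
Then $\vartheta\geq1$, $\vartheta_1>0$ and $\vartheta(ac)\asymp a_1\cdots a_r$. Poisson summation along $X_1$ gives $\vartheta=\vartheta_1+O(a_1^{-N})$ at the points $ac$. Similarly $\CF=\CF_1+O(a_1^{-N})$, where $\CF_1$ is formed with $\theta^{(1)}_\Phi$. Hence, locally uniformly in $u\in\BC$,
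$$\CF\vartheta^u=\CF_1\vartheta_1^u+O(a_1^{-N}).$$
The function $\CF_1\vartheta_1^u$ is left $N_{X_1}(\BA)$-invariant and transforms under $GL(X_1)$ by $|\cdot|^{n+u}$. Its exponent is therefore $x(u)=\frac{m+1}2-l+u$.

Choose a good place $v$ at which all the data are spherical, and put $z_u=\sP^1(q^{x(u)})\in\CH(H_v)$. By \eqref{E:divide}, $z_u$ kills $\CF_1\vartheta_1^u$, so $z_u(\CF\vartheta^u)$ is rapidly decreasing. For the same reason $\theta_{z_0\Phi}$ is rapidly decreasing. The integral
$$J(s,u)=\int_{[H]}z_u(\CF\vartheta^u)(h)E_H(h,s)\,dh$$
is meromorphic on $\BC^2$, and its only poles are those of $E_H$. The transpose of $z_u$ acts on $E_H(\cdot,s)$ by $p(s,u)=\prod_y(q^{x(u)}-q^y)$, with $y$ as in \eqref{E:satake}. By \eqref{E:B},
$$\kappa\,(s-\rho)\,(B(s,\Phi);f,f')=\Lambda(s,0),\qquad\text{where}\quad\Lambda(s,u)=\frac{(s-\rho)J(s,u)}{p(s,u)} .$$

We claim that $\Lambda$ is holomorphic at $(\rho,0)$. At $s=\rho$ the numbers \eqref{E:satake} are $\frac{m-1}2,\dots,\frac{1-m}2$. If $l=0$, then $p(\rho,0)\neq0$ and the claim is clear. If $1\leq l\leq r$, exactly one factor of $p$ vanishes at $(\rho,0)$, namely the one with $y=s+\frac{r+1}2-l$. So $p$ is a unit times $u-(s-\rho)$ near this point. It is enough to show that the meromorphic function $J(s,s-\rho)$ vanishes identically.

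Take $\Re(s)\ll0$, away from the poles of $E_H$. The cuspidal support of $E_H$ lies on the minimal parabolic subgroup. On the ray $(t,\dots,t,1,\dots,1)$, with $k$ entries $t$, each character in its constant term is $t^{k(\rho-s)}$ or $t^{(2i-k)s+O(1)}$ with $1\leq i\leq k$. The first of these dominates. An automorphic form is bounded in terms of its cuspidal exponents \cite[I.4.1]{MW}, so
$$E_H(ac,s)\ll(a_1\cdots a_r)^{\rho-\Re(s)}(1+\log a_1)^C .$$
For $u=s-\rho$, the factor $\vartheta^u$ cancels this power. By \eqref{E:bound}, the product of $\CF\vartheta^u$ with any right translate of $E_H(\cdot,s)$ is integrable. We may therefore move $z_u$ onto $E_H$, and we get
$$J(s,s-\rho)=p(s,s-\rho)\int_{[H]}\CF\vartheta^{s-\rho}E_H(h,s)\,dh=0 .$$
This proves the claim.

For small real $u<0$ the function $\CF\vartheta^u$ is integrable and $p(\rho,u)\neq0$. Hence
$$\Lambda(\rho,u)=\frac{\kappa}{p(\rho,u)}\int_{[H]}z_u(\CF\vartheta^u)\,dh=\kappa\int_{[H]}\CF\vartheta^u\,dh .$$
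Let $u\to0$ and use dominated convergence.
\end{proof}

\begin{thm}\label{T:test}
Let $f,f'$ be rapidly decreasing, and suppose that one of them has no lift to $V_c$. Then $\CE(s;f,f')$ is holomorphic at $s=l/2$, and
$$\int_{[H]}\theta_\vphi(f)\,\ol{\theta_{\vphi'}(f')}\,dh=c_l\,\CE(\tfrac l2;f,f'),$$
the integral being absolutely convergent.
\end{thm}
\begin{proof}
The integrand is $\CF$ for $\Phi=\vphi\otimes\ol{\vphi'}$. If $r<e$, the integral over $[G\times G\times H]$ converges absolutely by Lemma \ref{L:cusp}, and we apply Theorem \ref{T:SW} (i) or (ii). Let $r\geq e$. Proposition \ref{P:residue} shows that $(B_{-1}(\Phi);f,f')=\int\CF$, and that $(B_{-2}(\Phi'');f,f')=0$ for every $\Phi''$. Also $(B_0^{V_c}(\Phi');f,f')=0$, by \eqref{E:B} for $V_c$. Now apply Theorem \ref{T:SW} (ii) or (iii).
\end{proof}

{\bf Remark.} Cusp forms are clean. So Proposition \ref{P:L2} and Theorem \ref{T:test} already give the Rallis inner product formula for every cuspidal representation whose lift is square-integrable, whether or not this is its first occurrence.

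\section{The doubling method on $L^2([G])$}\label{S:operator}
The operator $\CZ(s)$ does not in general continue as a bounded operator, since the continuous spectrum produces poles along whole vertical lines. A multiplier which removes the terms $\Xi_Y$ at both $s$ and $-s$ removes these poles as well.

Let $\CS$ be a dense subspace of $L^2([G])$ consisting of rapidly decreasing functions. A {\sl cleaning family} on $\CS$ is a finite sum $D(s)=\sum_i\gamma_i(s)D_i$ such that
\begin{itemize}
\item each $\gamma_i$ is entire of finite order, and each $D_i$ is a bounded operator with $D_i^*\CS\subset\CS$;
\item $D(s)=D(-s)$;
\item for $\Re(s)\gg0$ and all $f\in\CS$, the function $D(s)^*f$ is clean at $s$.
\end{itemize}
We shall use two examples. By Proposition \ref{P:vanish} (ii),
\begin{equation}\label{E:global}
D(s)=\Delta_{\frac12+s}\,\Delta_{\frac12-s}
\end{equation}
is a cleaning family on $\CP$. By \eqref{E:divide} and \eqref{E:Xi}, for a good place $v$,
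\begin{equation}\label{E:local}
D(s)=\sP^\chi(q^{\frac12+s})\,\sP^\chi(q^{\frac12-s})
\end{equation}
is a cleaning family on the space of all rapidly decreasing functions.

\begin{prop}\label{P:operator}
Let $D(s)$ be a cleaning family on $\CS$. Then $D(s)\CZ(s)$ extends to a meromorphic function $\CZ_D(s)$ on $\BC$ with values in the bounded operators on $L^2([G])$, and
$$\pair{\CZ_D(s)f',f}=\CE(s;D(s)^*f,f')\qquad\text{for $f,f'\in\CS$}.$$
\end{prop}
\begin{proof}
The functional equation has the form
$$E(x,s,\Phi)=\sum_jm_j(s)E(x,-s,\Phi_j),$$
where the $\Phi_j$ are finitely many standard sections and the $m_j$ are matrix coefficients of the intertwining operator. By M\"uller \cite{Mu}, the $m_j$ and the functions $s\mapsto E(x,s,\Phi)$ are meromorphic of finite order. A Siegel Eisenstein series has only finitely many poles in $\Re(s)\geq0$ \cite{T}. So there is a non-zero entire function $b$ of finite order such that $bE(x,\cdot,\Phi)$ and all the $bm_j$ are entire. Multiply $b$ by $\exp(s^{4k+2})$ with $k$ large. Then all the $b\gamma_i$ and $b\gamma_im_j$ are bounded in vertical strips.

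Fix a large $\sigma$. On the lines $\Re(s)=\pm\sigma$ we have $b(s)\gamma_i(s)E(x,s,\Phi)\ll\|x\|^C$, by absolute convergence and the functional equation. By the Phragm\'en--Lindel\"of principle, applied for each $x$, the same bound holds between the lines. Hence
$$\beta(s;f,f')=b(s)\,\CE(s;D(s)^*f,f')=\sum_ib(s)\gamma_i(s)\,\CE(s;D_i^*f,f')$$
is entire, and bounded for $|\Re(s)|\leq\sigma$.

On $\Re(s)=\sigma$ it equals $b(s)\pair{D(s)\CZ(s)f',f}$. On $\Re(s)=-\sigma$ it equals
$$\sum_jb(s)m_j(s)\pair{D(s)\CZ_j(-s)f',f},$$
where $\CZ_j$ is formed with $\Phi_j$; here we use $D(s)=D(-s)$. So on both lines $|\beta|\leq C\|f\|\,\|f'\|$, with $C$ independent of $f$ and $f'$. By the three lines theorem this inequality holds in the whole strip. Thus $\beta$ is given by a locally bounded, weakly holomorphic family of operators, and such a family is holomorphic in norm. Divide by $b(s)$.
\end{proof}

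\begin{prop}\label{P:bounded}
Let $D(s)$ be a cleaning family on $\CS$, and put $D=D(l/2)$. Let $\CS'\subset\CS$ be a subspace such that the functions in $D^*\CS'$ have no lift to $V_c$. Then $\theta_\vphi\circ D^*$ extends to a bounded antilinear map $T_\vphi$ from the closure of $\CS'$ to $L^2([H])$. For $f,f'$ in this closure, $\CZ_D(s)D^*f'$ is holomorphic at $l/2$, and
\begin{equation}\label{E:TT}
\pair{T_\vphi f,T_{\vphi'}f'}=c_l\,\pair{\CZ_D(s)D^*f',f}\big|_{s=l/2}.
\end{equation}
\end{prop}
\begin{proof}
Let $f\in\CS$ and $f'\in\CS'$. By Proposition \ref{P:operator},
$$\pair{\CZ_D(s)D^*f',f}=\sum_i\gamma_i(s)\,\CE(s;D_i^*f,D^*f').$$
By Theorem \ref{T:test}, each term is holomorphic at $l/2$, and $c_l$ times the value of the sum is $\int\theta_\vphi(D^*f)\ol{\theta_{\vphi'}(D^*f')}\,dh$. The Laurent coefficients of $\CZ_D$ are bounded operators. Taking $\vphi=\vphi'$ and $f=f'$ gives the boundedness of $T_\vphi$, and the other assertions follow by density.
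\end{proof}

\section{Inner product formulae}\label{S:inner}
\subsection{The Plancherel formula}
Apply Proposition \ref{P:bounded} to the family \eqref{E:global}, for which $D=D^*=\Delta$. By Proposition \ref{P:vanish} (i) we may take $\CS'=\CP_\adm$. By \eqref{E:TT}, $T_\vphi$ vanishes on the kernel of $\Delta$ in $L^2_\adm$. We can therefore define
$$\Theta_\vphi:\Delta L^2_\adm\to L^2([H]),\qquad\Theta_\vphi(\Delta f)=T_\vphi f .$$
This is the unique map which agrees with the theta integral on $\Delta\CP_\adm$ and for which $\Theta_\vphi\circ\Delta$ is bounded. On cusp forms $\Delta=1$, so there it is the usual lift.

Decompose $L^2_\reg=\int^\oplus\pi\,d\mu(\pi)$ into irreducible representations by means of a maximal abelian subalgebra of the commutant of $G(\BA)$ which contains the $\Delta_x$. A representation may occur at several points of the base.

\begin{thm}[Plancherel formula]\label{T:plancherel}
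For almost all $\pi$, the zeta integral $Z(s;\cdot,\cdot)$ on $\pi$ has meromorphic continuation and is holomorphic at $s=l/2$. For $f,f'$ in the dense subspace $\Delta L^2_\adm$ of $L^2_\reg$ we have
$$\pair{\Theta_\vphi(f),\Theta_{\vphi'}(f')}=c_l\int Z(\tfrac l2;f_\pi,f'_\pi)\,d\mu(\pi).$$
\end{thm}
\begin{proof}
For $\Re(s)\gg0$, the operator $\CZ_D(s)=D(s)\CZ(s)$ preserves $L^2_\reg$ and commutes with the chosen abelian algebra. By continuation, so do the Taylor coefficients of the entire function $b(s)\CZ_D(s)$. They are therefore decomposable, and for almost all $\pi$ their fibres sum to an entire function. This gives meromorphic fibres $\CZ_D(s)_\pi$.

The fibre of $D(s)$ is a scalar polynomial $D_\pi(s)$, and $D_\pi(l/2)=\Delta_\pi$ is real and non-zero almost everywhere. Comparing at the large rational values of $s$, we see that $D_\pi(s)^{-1}\CZ_D(s)_\pi$ continues the operator $\CZ(s)$ on $\pi$, for almost all $\pi$. By Proposition \ref{P:bounded}, the polar coefficients of $\CZ_D$ at $l/2$ vanish on $L^2_\reg$, hence on almost all fibres.

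Finally, write $f=\Delta f_1$ and $f'=\Delta f_1'$ with $f_1,f'_1\in L^2_\reg$. The right side of \eqref{E:TT} for $f_1,f_1'$ is
$$c_l\int\Delta_\pi^2\,Z(\tfrac l2;f_{1,\pi},f'_{1,\pi})\,d\mu(\pi)=c_l\int Z(\tfrac l2;f_\pi,f'_\pi)\,d\mu(\pi).\qedhere$$
\end{proof}

\subsection{The discrete spectrum}
Let $\pi=\otimes\pi_v$ be an irreducible unitary representation of $G(\BA)$. For factorizable data and $\Re(s)\gg0$, the zeta integral is an Euler product \cite{PSR,Li1,LR}:
$$Z(s;f,f')=L(s+\tfrac12,\pi\times\chi^{-1})\,Z^*(s;f,f'),$$
where
$$Z^*(s;f,f')=\frac{\prod_{v\in S}Z_v^*(s;f_v,f'_v)}{\prod_{i=0}^{n-1}L^S(2s+n-i,\eta^{m+i})}.$$
Here $S$ is a finite set of places outside which everything is unramified, and $Z_v^*$ is the local zeta integral divided by the local $L$-factor of Lapid--Rallis. Each $Z_v^*$ is holomorphic at $l/2$ \cite{Y2}, and the denominator is finite and non-zero there.

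\begin{thm}[Inner product formula]\label{T:discrete}
Let $\pi\subset L^2_\reg$ be irreducible. Then $\pi\subset\Delta L^2_\adm$. Let $\Theta(\pi)$ be the span of the $\Theta_\vphi(f)$, with $f$ an automorphic form in $\pi$.

(i) The function $L(s+\frac12,\pi\times\chi^{-1})Z^*(s;f,f')$ is holomorphic at $l/2$, and
$$\pair{\Theta_\vphi(f),\Theta_{\vphi'}(f')}=c_l\Big(L(s+\tfrac12,\pi\times\chi^{-1})\,Z^*(s;f,f')\Big)\Big|_{s=l/2}.$$
Orthogonal copies of $\pi$ in $L^2_\reg$ have orthogonal lifts.

(ii) The space $\Theta(\pi)$ is zero, or is an irreducible space of square-integrable automorphic forms isomorphic to $\otimes_v\theta(\pi_v)$.

(iii) Suppose that $L(s,\pi\times\chi^{-1})$ is holomorphic at $\frac{l+1}2$. Then $\Theta(\pi)\neq0$ if and only if $L(\frac{l+1}2,\pi\times\chi^{-1})\neq0$ and, for every $v$, the integral $Z_v^*(l/2)$ is non-zero on some Siegel--Weil section attached to $V_v$.
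\end{thm}
\begin{proof}
The $\pi$-isotypic subspace of $L^2_\reg$ has finite multiplicity. The operator $\Delta$ is injective on it and commutes with $G(\BA)$, so it is bijective there. This subspace is the sum of the atoms of $\mu$ of type $\pi$. Hence Theorem \ref{T:plancherel} gives $\pair{\Theta_\vphi(f),\Theta_{\vphi'}(f')}=c_lZ(l/2;f,f')$ for all $f,f'$ in it. This proves (i) and (iii).

On $\CP_\adm$, the map $(\vphi,f)\mapsto T_\vphi f$ is $G$-invariant and $H$-equivariant, for the actions of the finite adelic groups, the maximal compact subgroups and the Lie algebras. These relations pass to automorphic forms $f\in L^2_\adm$. Indeed, write $f=R(\alpha)f$ with $\alpha$ smooth, compactly supported and finite under the maximal compact subgroup. Choose $f_j\in\CP_\adm$ with $f_j\to f$. Then $R(\alpha)f_j\in\CP_\adm$ converges to $f$ in $L^2$ together with all its derivatives.

It follows that $\Theta(\pi)$ is a quotient of the tensor product of the big theta lifts of the $\pi_v$. It is admissible and unitary, hence semisimple. Now (ii) follows from local Howe duality, as in \cite[\S7]{KR}.
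\end{proof}

{\bf Remark.} At a finite place, the local condition in (iii) is equivalent to $\theta(\pi_v)\neq0$; see \cite[\S11]{GQT} and \cite{Y2}.

For an example, let $n=2n_1$ with $n_1\geq2$, and let $\pi$ be a residual representation of $U(n_1,n_1)$ with cuspidal support $\tau_1|\det|^{1/2}$ on the Siegel Levi subgroup. It is regular for every $V$. Up to finitely many local factors, the norm of its lift is given by $L(\frac l2,\tau_1\times\chi^{-1})L(\frac l2+1,\tau_1\times\chi^{-1})$. For $l=1$ this involves the central value.

\section{Multiplicities}\label{S:mult}
\begin{thm}\label{T:mult}
Let $\pi\subset L^2([G])$ be irreducible. Suppose that, for some good place $v$, the representation $\pi_v$ is unramified and the Satake parameter of $\pi_v\otimes\chi^{-1}$ contains none of the numbers $q^{\pm(l\pm1)/2}$. Then every copy of $\pi$ lies in $L^2_\reg$. If $\sigma=\Theta(\pi)$ is non-zero, then $\Theta$ is a bijection from the copies of $\pi$ in $L^2([G])$ to the copies of $\sigma$ in $L^2([H])$, and the two multiplicities are equal.
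\end{thm}
The hypothesis holds for every $\pi$ if $l>n$. For $l\neq1$ it also holds whenever $\pi_v$ is unramified and generic at some good place, since the exponents of $\pi_v$ then have real part of absolute value less than $\frac12$.

The first assertion follows from the description of $L^2_\reg$ by cuspidal supports: by (U3), a copy which is not regular would have one of the excluded numbers in its Satake parameter. By Theorem \ref{T:discrete}, the lift then induces an injection of the multiplicity space of $\pi$ into that of $\sigma$. To prove surjectivity we double $H$ in place of $G$.

\subsection{A lemma}
Write $\sP=\sP^{\chi'}\in\CH(H_v)[X]$, and let $\sP[X,X']$ be the polynomial $(\sP(X)-\sP(X'))/(X-X')$. Put
$$y_s=\begin{cases}\sP(q^{s+\frac12})\,\sP[q^{s-\frac12},q^{l-\frac12-s}]&\text{if $l\geq1$},\\ \sP(q^{s+\frac12})\,\sP(q^{s-\frac12})&\text{if $l=0$}.\end{cases}$$
By (U2), the number $q^{(l+1)/2}$ is not a root of $\sP$ on $\sigma_v$. The number $q^{(l-1)/2}$ is a simple root if $l\geq1$, and is not a root if $l=0$. So $y_{l/2}$ acts on the spherical vector of $\sigma_v$ by a non-zero scalar.

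\begin{lem}\label{L:kernel}
Let $E(x,s)$ be a Siegel Eisenstein series on $H^\Box$ attached to a standard section of $I(s,\chi')$. Fix $h'\in H(\BA)$, and put $\CK_s(h)=E(\iota(h,h'),s)$. Then $y_s\CK_s$ is meromorphic with values in $L^2([H])$ for $\Re(s)>\frac l2-\frac14$.
\end{lem}
\begin{proof}
For generic $s$, the constant term of $E$ along the stabilizer of $X_k$ in $H^\Box$ is a sum of terms indexed by $i+j=k$ (see \cite[II.1.7]{MW}, or iterate \cite[Proposition 7.4]{X}). Restricted to $H$, the term $(i,j)$ has the exponents
$$s+\tfrac12,\dots,s+i-\tfrac12,\qquad -s+\tfrac12,\dots,-s+j-\tfrac12$$
along $X_k$. The term $(0,k)$ transforms under $GL(X_k)$ by $\chi'(\det)|\det|^{m/2-s}$. By \eqref{E:divide}, $y_s$ kills all the terms with $i\geq1$ or $j\geq e$.

Fix a small $\epsilon>0$. Given $a\in A^+$, let $k$ be the largest index with $a_k/a_{k+1}\geq a_1^\epsilon$. Then $a_{k+1}\leq a_1^{r\epsilon}$. The points $\iota(ac,h')$ lie in a Siegel set of $H^\Box$, so there $E$ differs from this constant term by $O(a_1^{-N})$ \cite[I.2.10]{MW}. If $k\geq e$, it follows that $y_s\CK_s(ac)\ll a_1^{-N}$. If $k<e$, then up to an error of the same kind,
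$$|y_s\CK_s(ac)|^2\prod_ia_i^{2i-1-m}\ll a_1^{C\epsilon}\prod_{i\leq k}a_i^{2i-1-2\Re(s)}\leq a_1^{C\epsilon-\frac12},$$
with $C$ independent of $\epsilon$. The last inequality holds because the partial sums $t(t-2\Re(s))$ are at most $-\frac12$ for $1\leq t\leq l-1$.

By \eqref{E:measure}, this gives a square-integrable majorant, locally uniformly in $s$ outside a discrete set. At a point of that set, clear the pole of $E$ and apply the maximum principle.
\end{proof}

\subsection{Proof of surjectivity}
Let $D$ be the value at $l/2$ of the family \eqref{E:local}. It acts on the spherical vector of $\pi_v$ by a non-zero scalar. We consider only vectors $\vphi$ whose component at $v$ is $D\vphi_v^0$. By (U1), the lifts $\Theta_\vphi(f)$ with such $\vphi$ and with $f\in\pi^{K_v}$ span $\sigma^{K_v}$.

By Lemma \ref{L:cusp} with $G$ and $H$ interchanged, and by \eqref{E:divide}, the function $\theta_\vphi(\cdot,h)$ is rapidly decreasing on $[G]$. By (U3) we have $\theta^{(e)}_\vphi=0$, so $\theta_\vphi(g,\cdot)$ lies in $L^2([H])$, with norm $O(\|g\|^C)$. By Proposition \ref{P:bounded}, the theta integral is a bounded map $\theta_\vphi:L^2([G])\to L^2([H])$. It extends $\Theta_\vphi$, by the uniqueness of the latter. Its transpose is the bounded map
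$$\theta^t_\vphi(u)(g)=\int_{[H]}\theta_\vphi(g,h)\ol{u(h)}\,dh,\qquad \pair{\theta_\vphi^t(u),f}=\pair{\theta_\vphi(f),u}.$$

Let $\sigma'\subset L^2([H])$ be any copy of $\sigma$, and let $u\in\sigma'$ be a $K_v$-fixed automorphic form. We claim that
\begin{equation}\label{E:preserve}
\theta_\vphi\theta^t_\vphi(u)\in\sigma'.
\end{equation}
By Fubini's theorem,
$$\ol{\theta_\vphi\theta_\vphi^t(u)(h')}=\int_{[H]}\Big(\int_{[G]}\theta_\vphi(g,h)\ol{\theta_\vphi(g,h')}\,dg\Big)\ol{u(h)}\,dh .$$
The inner integrand is rapidly decreasing. So by \eqref{E:B}, the inner integral agrees with the regularized theta integral for the pair $(H^\Box,G)$, up to the volume of $[G]$. By Theorem \ref{T:SW} (ii), it is a non-zero constant times $\CK'_{l/2}(h)$, where
$$\CK'_s(h)=\chi'(\det h')^{-1}E(\iota(h,h'),-s,\Phi)$$
for the corresponding standard section $\Phi$ on $H^\Box$, and $\CK'_s$ is holomorphic at $l/2$.

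By the functional equation, $\CK'_s$ is a finite combination, with meromorphic coefficients, of functions as in Lemma \ref{L:kernel}. Hence
$$U_s(h')=\int_{[H]}(y_s\CK'_s)(h)\,\ol{u(h)}\,dh$$
is meromorphic for $\Re(s)>\frac l2-\frac14$. Its value at $l/2$ is a non-zero constant times $\ol{\theta_\vphi\theta_\vphi^t(u)(h')}$. For $\Re(s)\gg0$, the operator $y_s$ kills the terms $\Xi_Y$ in \eqref{E:orbits}. Unfolding the remaining term shows that $\ol{U_s}$ is obtained from $u$ by convolution with an integrable function on $H(\BA)$. So $\ol{U_s}$ lies in $\sigma'$, and in fact in a finite-dimensional subspace which is determined by the level and the compact types of $\Phi$. By continuation this remains true at $s=l/2$, which proves \eqref{E:preserve}.

Now suppose that $\sigma'$ is orthogonal to the lifts of all copies of $\pi$. Then each $\theta^t_\vphi(u)$ is orthogonal to the $\pi$-isotypic subspace of $L^2([G])$. On the other hand, it belongs to this subspace. Away from $v$ this follows from local Howe duality, as in Theorem \ref{T:discrete} (ii). At $v$ it follows from (U1), which shows that $\CH(G_v)$ acts on $\theta^t_\vphi(u)$ by the character of $\pi_v$. Thus $\theta^t_\vphi(u)=0$.

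Let $j:\sigma\to\sigma'$ be an isomorphism, and let $u\in\sigma^{K_v}$. Apply \eqref{E:preserve} to $\sigma$ and to the graph of $j$. The vector
$$\theta_\vphi\theta^t_\vphi(u)=\theta_\vphi\theta_\vphi^t(u+ju)$$
lies in both, so it is zero. Hence $\theta_\vphi^t(u)=0$ for all our $\vphi$. This says that $u$ is orthogonal to a spanning set of $\sigma^{K_v}$. So $\sigma^{K_v}=0$, contrary to (U2). This completes the proof of Theorem \ref{T:mult}. \qed

\section{Appendix: Proof of Proposition \ref{P:vanish}}\label{S:appendix}
Write $W=\bigoplus_i(Y_i\oplus Y_i^*)\oplus W_0$, so that $M=\prod_iGL(Y_i)\times U(W_0)$. All the integrals below converge absolutely, because $\xi$ is rapidly decreasing on $P(F)\bs G(\BA)$. We use the following fact in both parts. The integral
\begin{equation}\label{E:mellin}
\int_{[GL(Y_i)]}\chi(\det a)|\det a|^{x}\,\delta_P(a)^{-1/2}\,\ol{\xi(ag)}\,da
\end{equation}
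vanishes if $i\notin I$, by cuspidality or by orthogonality of characters. For $i\in I$ it vanishes if $\hat\xi$ vanishes on $\lambda_i=-\bar x$.

\medskip
{\sl Proof of (i).} This is Rallis's tower computation \cite{R}. We argue by induction on $t$, for an arbitrary Schwartz function $\vphi$. For $t=0$ the assertion is the definition of admissibility.

Let $t\geq1$ and $W'=Y_1^\perp/Y_1$. Unfolding gives
$$\theta_\vphi(f_\xi)(1)=\int_{P(F)\bs G(\BA)}\theta_\vphi(g,1)\ol{\xi(g)}\,dg ,$$
where $\theta_\vphi$ is now a theta kernel for $(W,V_c)$. We may replace it by its constant term along $N_{Y_1}$. In the mixed model attached to $Y_1$, this constant term is
$$\sum_x\ell_x\big((\omega(g)\vphi)(x)\big).$$
Here $x$ runs over the $n_1$-tuples in $V_c$ which span a totally isotropic subspace $\langle x\rangle$, and $\ell_x$ is a functional on the Weil representation of $(W',V_c)$. As a function on $U(W')$, the $x$-th term is a theta kernel for $W'$ and $V_x=\langle x\rangle^\perp/\langle x\rangle$. There are three cases.

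The term $x=0$ transforms under $GL(Y_1)$ by $\chi(\det)|\det|^{(n-d)/2}$. It leads to \eqref{E:mellin} with $i=1$, and for $n_1=1$ the exponent is $\frac{n-d}2-\frac{n-1}2=\frac{1-d}2$. So it contributes zero.

Suppose $0<\operatorname{rank}x<n_1$, and view $x$ as a linear map. The terms with a given kernel are invariant under the adelic points of the unipotent radical of a proper parabolic subgroup of $GL(Y_1)$. After unfolding the sum over the kernels, they contribute zero because $\tau_1$ is cuspidal.

Suppose $\operatorname{rank}x=n_1$. Then $V_x$ lies in the Witt tower of $V$ and has dimension $\dim W'-d$. In the Iwasawa decomposition for $Q_{Y_1}$, fix the $GL(Y_1)$-component and the compact component. The restriction of $\xi$ to $U(W')$ satisfies the hypothesis of (i) with $t-1$ factors. So the integral over $U(W')$ vanishes by induction. \qed

\medskip
{\sl Proof of (ii).} After unfolding, it suffices to show that
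$$\int_{(P\cap Q_Y)(F)\bs G(\BA)}\Xi_Y(g,g')\ol{\xi(g)}\,dg=0$$
for one $Y\neq0$ in each $P(F)$-orbit. By the Bruhat decomposition we may assume that $M_Y$ contains the standard minimal Levi subgroup. Then $P\cap N_Y=(M\cap N_Y)(N_P\cap N_Y)$, and $\Xi_Y$ is invariant under the adelic points of this group by \eqref{E:Xi}. If $M\cap N_Y\neq1$, the integral vanishes by cuspidality.

Otherwise $M\subset M_Y$, and $Y$ is a sum of some of the spaces $Y_i$ and $Y_i^*$. Integrate first over $[N_P\cap Q_Y]$; this preserves \eqref{E:Xi}. For each summand of $Y$, the group $GL(Y_i)$ acts trivially on $Y^\perp/Y$. So the integral over $[GL(Y_i)]$ has the form \eqref{E:mellin}, and it vanishes unless $i\in I$.

We may thus assume that $Y$ is a sum of $k$ lines with indices in $I$. Then $P$ meets $GL(Y)$ in a Borel subgroup. Counting roots gives
$$\delta_{P\cap Q_Y}=\delta_P^{1/2}\,\delta_Y^{1/2}\,\delta_{P\cap M_Y}^{1/2}\qquad\text{on $M$}.$$
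Let $a$ be the coordinate on the line which this Borel subgroup stabilizes, and let $i$ be the index of that line. In the variable $a$, the function $\bar\xi$ is integrated against
$$\chi(a)|a|^{s+\frac n2}\,\delta_{P\cap Q_Y}(a)^{-1}=\chi(a)|a|^{s+\frac n2-\frac{n-k}2-\frac{k-1}2}\,\delta_P(a)^{-\frac12}=\chi(a)|a|^{s+\frac12}\,\delta_P(a)^{-\frac12}.$$
This is \eqref{E:mellin} with $x=\pm(s+\frac12)$, according as the line is $Y_i$ or $Y_i^*$. It vanishes by hypothesis. \qed

\end{document}
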